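\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calL}{\mathcal L}
\newcommand{\sfS}{\mathsf S}
\newcommand{\sfr}{\mathsf r}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\fluct}{\operatorname{fluct}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
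\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Fluctuations for disconnected droplets]{The two-dimensional Coulomb gas: fluctuations for disconnected droplets at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the planar Coulomb gas at any inverse temperature $\beta>0$, in a smooth potential whose droplet has finitely many smoothly bounded components. The shapes and relative positions of the components are arbitrary. We prove that the fluctuation of a smooth linear statistic is asymptotically the sum of a Gaussian variable and an independent discrete Gaussian variable. The latter oscillates with the number $n$ of particles and is described by a Riemann theta function. This behaviour was predicted by Lebl\'e and Serfaty, and was known for $\beta=2$ under radial symmetry or compatibility conditions on a ring-shaped gap. The main step is an asymptotic formula for the ratio of consecutive partition functions.
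\end{abstract}

\maketitle

\section{Introduction}

\subsection{Coulomb droplets with several components}
When the droplet of a Coulomb gas is disconnected, the number of particles near each component is random, and this affects the fluctuations of linear statistics at leading order. Ameur, Charlier and Cronvall \cite{ACC} computed the effect for radially symmetric potentials at $\beta=2$, and found an oscillating discrete Gaussian distribution. Lebl\'e and Serfaty \cite{LS} had earlier stated that a Gaussian convolved with a discrete Gaussian is to be expected for general potentials and all $\beta$. We prove this for smooth potentials and determine all the parameters.

\subsubsection{Potential theoretic background}
We use the normalizations $dA=dxdy/\pi$ and $\Delta=\partial\bar\partial$, and we identify a density with respect to $dA$ with the corresponding measure. For compactly supported signed measures, put $\mu(f)=\int f\,d\mu$ and
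$$U^\mu(z)=\int\log\frac1{|z-w|}\,d\mu(w),\qquad \langle\mu,\nu\rangle=\nu(U^\mu),\qquad I(\mu)=\langle\mu,\mu\rangle .$$
If $\theta$ has total mass zero and finite energy, then
\begin{equation}\label{dir}
\theta(u)=\tfrac12\int\nabla U^\theta\cdot\nabla u\,dA,\qquad I(\theta)=\tfrac12\|\nabla U^\theta\|_2^2 .
\end{equation}

Let $Q:\C\to\R\cup\{+\infty\}$ be lower semicontinuous, finite on a set of positive capacity, and such that $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. The equilibrium measure $\sigma$ minimizes $I(\mu)+\mu(Q)$ among probability measures; the minimum is denoted $I_Q$, and $S=\supp\sigma$ is the droplet. The obstacle function $\check Q=\mathrm{const}-2U^\sigma$ is such that $\zeta:=Q-\check Q$ is nonnegative and vanishes on $S$. See \cite{ST}.

\subsubsection{Class of potentials}\label{class}
We assume throughout that
\begin{enumerate}
\item $Q$ is $C^\infty$-smooth and $\Delta Q>0$ in a neighbourhood of $S$;
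\item $\zeta>0$ on $\C\setminus S$;
\item $\partial S$ consists of finitely many disjoint smooth Jordan curves.
\end{enumerate}
Then $\sigma=\Delta Q\,\1_S\,dA$. Outside $S$ and near it, $\zeta$ is smooth up to the boundary and comparable to $\dist(\cdot,S)^2$. Let $S_0,\dots,S_N$ be the components of $S$; they may be multiply connected, nested, or side by side. Put
$$\tau_i=\sigma(S_i),\qquad \sigma_i=\tau_i^{-1}\sigma|_{S_i},\qquad L=\log\Delta Q .$$
We let $\Omega_i$ be the $\eps_0$-neighbourhood of $S_i$, with $\eps_0$ small and fixed, and $\Omega=\bigcup\Omega_i$.

\subsubsection{The Gibbs measure and its free energy}
Fix $\beta>0$ and write
$$b=\frac\beta2,\qquad \varkappa=1-\frac\beta4 .$$
The Coulomb gas is the probability measure on $\C^n$ given by
$$d\mathbb P_n=\frac1{Z_n}e^{-bH_n}dA_n,\qquad H_n=\sum_{j\ne k}\log\frac1{|z_j-z_k|}+n\sum_jQ(z_j),$$
where $dA_n=dA(z_1)\cdots dA(z_n)$. We set $\fluct_nf=\sum_jf(z_j)-n\sigma(f)$.

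Apart from classical analysis, our proofs use one result from the literature. It is a special case of a theorem of Bauerschmidt, Bourgade, Nikula and Yau, whose $\beta$ is our $b$.

\begin{thmA}[{\cite[Theorem 1.1]{BBNY}}]
There is a constant $c_\beta$, depending only on $\beta$, such that for every $Q\in C^\infty(\C)$ in the above class, the number $R_n$ defined by
\begin{equation}\label{FE}
\log Z_n=-bn^2I_Q+\frac b2n\log n-\varkappa n\sigma(L)+c_\beta n+R_n
\end{equation}
satisfies $R_n=O(n^{24/25})$.
\end{thmA}

\subsubsection{Two families of charges}
For $a\in\R^{N+1}$ with $\sum a_i=0$, let $\omega_a$ be the signed measure on $\partial S$ such that
$$\omega_a(S_i)=a_i,\qquad U^{\omega_a}\text{ is constant on each }S_i .$$
For a real function $f$ which is smooth near $S$, let $\xi_f$ be the signed measure on $S$ such that
$$\xi_f(S_i)=0,\qquad 2U^{\xi_f}-f\text{ is constant on each }S_i .$$
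These measures are unique, since the difference of two solutions has zero energy. To construct them, let $f^S$ be the bounded continuous function which equals $f$ on $S$ and is harmonic elsewhere. The measures $-\Delta f^S$ with $f$ locally constant form an $N$-dimensional space, so they give all the $\omega_a$. For general $f$ we have $\xi_f=-\Delta f^S-\omega_a$ with a suitable $a$. Thus $\xi_f$ equals $-\Delta f\,dA$ in the interior of $S$ and has a smooth density along $\partial S$. We define
\begin{equation}\label{ev}
e_f=\frac\varkappa b\Big(\int_S\Delta f\,dA-\xi_f(L)\Big),\qquad v_f=\frac1b\,\xi_f(f)=\frac2b\,I(\xi_f).
\end{equation}

\subsection{Fluctuations with a discrete Gaussian part}
Let $\calL_n=\{m-n\tau:\ m\in\Z^{N+1},\ \sum m_i=n\}$, where $\tau=(\tau_0,\dots,\tau_N)$, and put
$$\Theta_n(f)=\sum_{a\in\calL_n}\exp\big(-bI(\omega_a)-\varkappa\,\omega_a(L)+\omega_a(f)\big).$$
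The quadratic form $a\mapsto I(\omega_a)$ is positive definite; it is the inverse of the capacitance form of the conductors $S_i$. Hence $\Theta_n(f)$ is a Riemann theta series in $N$ variables. It depends on $n$ only through the fractional parts of the numbers $n\tau_i$. Our main result is the following.

\begin{thm}\label{main}
Let $\beta>0$, let $Q$ be as in \ref{class}, and let $f$ be a bounded measurable real function which is smooth near $S$. Then, as $n\to\infty$,
$$\log\mathbb E_n\,e^{\fluct_nf}=e_f+\frac12v_f+\log\frac{\Theta_n(f)}{\Theta_n(0)}+o(1).$$
\end{thm}

Let $n_i$ be the number of particles in $\Omega_i$, and $\mathbf n=(n_0,\dots,n_N)$. The proof also gives the next statement.

\begin{cor}\label{counts}
The total variation distance between the law of $\mathbf n-n\tau$ and the discrete Gaussian law
$$a\mapsto\Theta_n(0)^{-1}\exp\big(-bI(\omega_a)-\varkappa\,\omega_a(L)\big),\qquad a\in\calL_n,$$
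tends to zero. Conditionally on $\mathbf n-n\tau=a$, where $a\in\calL_n$ stays bounded, $\fluct_nf-\omega_a(f)$ converges in distribution to the normal law with mean $e_f$ and variance $v_f$.
\end{cor}

\begin{ex}
Suppose that $S_0$ lies inside $S_1$, across a gap $\{r_1<|z|<r_2\}$, and that $Q$ is radial. Then $I(\omega_a)=a_0^2\log(r_2/r_1)$, so $n_0$ has asymptotic weights
$$\Big(\frac{r_1}{r_2}\Big)^{b(n_0-n\tau_0-\alpha)^2},\qquad \alpha=\Big(\frac1\beta-\frac14\Big)\frac{\log(\Delta Q(r_2)/\Delta Q(r_1))}{\log(r_2/r_1)} .$$
For $\beta=2$ this is the distribution found in \cite{ACC}. For any droplet with two components, $I(\omega_a)$ has the same form, with $r_2/r_1$ the conformal modulus of the ring domain between them.
\end{ex}

\subsection{Increments of the free energy}
Theorem A is far too coarse to detect the effect of one particle. The next result does so. We define $R_n$ by \eqref{FE} for all $Q$ in our class.

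\begin{thm}\label{incr}
For every $\beta>0$ and every $Q$ as in \ref{class},
$$R_{n+1}-R_n=\log\frac{\Theta_{n+1}(0)}{\Theta_n(0)}+o(1).$$
In particular, $R_{n+1}-R_n\to0$ if the droplet is connected.
\end{thm}

\subsubsection{Main strategy}
If the numbers $n_i$ are prescribed, a Ward identity gives Gaussian fluctuations, and the partition function factorizes over the components up to a convergent factor. What remains is to compare different values of $\mathbf n$. For this we need the connected case of Theorem \ref{incr}.

We prove it by showing that adding $k\approx n^{0.97}$ particles increases the suitably normalized logarithm of the partition function by at least $k$ times the increase from one particle, up to $o(k)$. The same holds for removing particles. Theorem A evaluates the effect of $k$ particles, so the two inequalities determine the effect of one.

This is modelled on Ginibre's convexity inequality for short-range systems \cite{G}. In the Coulomb case each new charge must be neutralized by displacing all the other particles. The cost of the displacement is a singular integral of the stress tensor, which we control by the Calder\'on--Zygmund weak type inequality. No information on the microscopic state of the gas is needed.

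\subsection{Comparison with earlier work}
The radial theory at $\beta=2$ is developed in \cite{ACC,ACC2}. The closest result to ours is that of Ameur and Cronvall \cite{AC}, who treat $\beta=2$ and two nested components. They require that the outer boundary of the gap be a level curve of the exterior conformal map of the inner boundary, and that $\log\Delta Q$ satisfy a compatibility condition. Theorem \ref{main} removes both conditions, as well as the restrictions on the topology and on $\beta$. To our knowledge it is new in this generality even for $\beta=2$. A multi-component free energy expansion for a special determinantal model is given in \cite{By}.

Gaussian fluctuations for connected droplets were proved in \cite{AHM} for $\beta=2$. For general $\beta$ they were proved in \cite{BBNY} for test functions in the bulk, and in \cite{LS} up to the boundary. The latter paper also covers disconnected droplets when $f$ satisfies flux conditions which remove the discrete part. Section \ref{sec3} follows the methods of these three papers.

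On the real line the analogue of Theorem \ref{main} is due to Borot and Guionnet \cite{BG} and Shcherbina \cite{Sh}, and our factorization over components follows an idea in \cite{Sh}. Those works can normalize each cut by Selberg's integral. Section \ref{sec4} is our substitute for this.

\subsection{Further comments}
Our error terms are $o(1)$, whereas \cite{ACC,AC} give rates in their settings. We have not tried to minimize the smoothness of $Q$ and $f$. We do not treat singular boundary points. Condition (2) excludes outposts, which are known to change the answer \cite{ACC2,AC,No}.

\subsection{Plan of this paper}
Section \ref{sec2} contains a priori estimates. In Section \ref{sec3} we study the gas with a prescribed number of particles near each component. In Section \ref{sec4} we compute the effect of adding one particle to a connected droplet. The main results are proved in Section \ref{sec5}.

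\section{Preparations}\label{sec2}

In this section we introduce the ensembles with prescribed particle numbers and estimate their energy. A configuration is identified with the measure $X=\sum\delta_{z_j}$. We write $\phi\mu$ for the push-forward of $\mu$ by a map $\phi$, and $J_\phi$ for the Jacobian. Vector fields are identified with complex-valued functions. Constants $C,c>0$ may depend on $Q$ and $\beta$, and $n$ is always large.

\subsection{Localization}
The following argument is taken from \cite{A}.

\begin{lem}\label{loc}
Let $f$ be bounded. Under the probability measure proportional to $e^{X(f)}d\mathbb P_n$, with probability $1-o(1)$, all particles are within distance $n^{-2/5}$ of $S$ and their mutual distances are at least $n^{-4}$.
\end{lem}

\begin{proof}
Given $z_2,\dots,z_n$, the density of $z_1$ is proportional to $e^{u-bnQ+f}$, where $u(z)=\beta\sum_{j\ge2}\log|z-z_j|$. Let $M=\max_S(u-bnQ)$, attained at $z_0$. The function $u-bnQ+Cn|z-z_0|^2$ is subharmonic near $z_0$. The sub-mean inequality for its exponential on $B(z_0,n^{-1/2})$ gives $e^M\le Cn\int e^{u-bnQ}dA$. By the maximum principle in $\C\setminus S$ we have $u\le M+bn\check Q$ everywhere. Hence the conditional density is at most $Cne^{2\|f\|_\infty}e^{-bn\zeta}$. Since $\zeta\ge c(1+\log^+|z|)$ outside $\Omega$, both claims follow by a union bound.
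\end{proof}

\subsection{Prescribed numbers of particles}
For a configuration $X$ and a measure $\mu$ of the same mass, put
$$F(X,\mu)=\iint_{z\ne w}\log\frac1{|z-w|}\,d(X-\mu)(z)\,d(X-\mu)(w).$$
Expanding the square gives
\begin{equation}\label{split}
H_n=n^2I_Q+F(X,n\sigma)+nX(\zeta).
\end{equation}
Call $m\in\Z^{N+1}$ \emph{admissible} if $\sum m_i=n$ and $|m-n\tau|\le n^{3/4}$. All estimates below are uniform over admissible $m$. Define
$$\mu_m=\sum_im_i\sigma_i,\qquad \zeta_m=\sum_i\frac{m_i}{\tau_i}\zeta\1_{\Omega_i},\qquad \calH_m=F(X,\mu_m)+X(\zeta_m),\qquad\theta=X-\mu_m .$$
On $\prod\Omega_i^{m_i}$ put $dX=dA_n/m!$, where $m!=\prod m_i!$, and
$$K_m=\int e^{-b\calH_m}dX,\qquad d\bP_m=K_m^{-1}e^{-b\calH_m}dX .$$
If $N=0$, then $m=n$, and $\bP_n$ is $\mathbb P_n$ conditioned on the event $\Omega^n$, which has probability $1-o(1)$.

Each component is itself a droplet. Extend $\zeta/\tau_i$ from $\overline{\Omega}_i$ to a function $\zeta_i$ which is smooth and positive off $S_i$ and equals $|z|^2$ for large $z$. Put $Q_i=\zeta_i-2U^{\sigma_i}$. On $\Omega_i$ the function $\tau_iQ_i-Q$ is harmonic. So $Q_i$ is a globally smooth potential in our class, with equilibrium measure $\sigma_i$. We use a superscript $i$ for the objects associated with $Q_i$ and $\Omega_i$. By Theorem A, \eqref{split} and Lemma \ref{loc},
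\begin{equation}\label{Ki}
\log K^i_p=-\varkappa p\Big(\log\frac p{\tau_i}+\sigma_i(L)\Big)+(c_\beta+1)p+\sfr_i(p),\qquad \sfr_i(p)=O(p^{24/25}).
\end{equation}

\subsection{The energy and its variations}
Let $\ell_0=n^{-1/2}$. Write $\delta_z^r$ for the uniform probability measure on the disc $B(z,r)$, and $X^r=\sum\delta^r_{z_j}$. The next lemma is the standard smearing estimate; cf.\ \cite{Se}.

\begin{lem}\label{smear}
Let $X$ have $p\le2n$ points, and let $\mu\ge0$ have compact support, mass $p$ and density $O(n)$. For $0<r\le\ell_0$,
$$0\le I(X^r-\mu)\le F(X,\mu)+p\log\frac1r+Cn .$$
If $X$ and $\mu$ are carried by $\Omega$ and $f$ is Lipschitz on $\overline\Omega$, then
$$|(X-\mu)(f)|\le C\|f\|_{\Lip}\big(n+I(X^{\ell_0}-\mu)\big)^{1/2}.$$
\end{lem}

\begin{proof}
Smearing does not increase the interaction of two positive charges. Moreover $I(\delta^r_z)=\log\frac1r+\frac14$ and $|\langle\delta_z^r-\delta_z,\mu\rangle|\le Cnr^2$. This gives the first claim. For the second, extend $f$ with compact support, use \eqref{dir}, and note that $|(X-X^{\ell_0})(f)|\le p\ell_0\|f\|_{\Lip}$.
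\end{proof}

We put $\calE=\calH_m+\frac n2\log n+C_0n$, with $C_0$ a large constant. Then
\begin{equation}\label{Ebd}
\calE\ge n+X(\zeta_m)+I(X^{\ell_0}-\mu_m),\qquad |\theta(f)|\le C\|f\|_{\Lip}\sqrt\calE .
\end{equation}
For a Lipschitz vector field $\psi$ on $\C$, write $[\psi](z,w)=\frac{\psi(z)-\psi(w)}{z-w}$ and
$$A[\psi]=-\re\iint_{z\ne w}[\psi]\,d\theta\,d\theta,\qquad \Lambda[\psi]=-bA[\psi]+X(\dv\psi).$$
Estimates of the following kind are due to Lebl\'e and Serfaty \cite{LS}; see \cite{RS} for all orders. We give a short proof which is special to the plane.

\begin{lem}\label{harn}
We have $|A[\psi]|\le4\Lip(\psi)\calE$. If $\Lip(\psi)\le\frac14$ and $\phi=\id+\psi$, then
$$F(\phi X,\phi\mu_m)=F(X,\mu_m)+A[\psi]+O\big(\Lip(\psi)^2\calE\big).$$
\end{lem}

\begin{proof}
For \emph{complex} $t$ with $|t|\Lip(\psi)\le\frac12$, put $\phi_t=\id+t\psi$ and
$$u(t)=\calE+F(\phi_tX,\phi_t\mu_m)-F(X,\mu_m)=\calE-\re\iint_{z\ne w}\log(1+t[\psi])\,d\theta\,d\theta .$$
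The function $u$ is harmonic. The density of $\phi_t\mu_m$ is $O(n)$, so $u\ge0$ by Lemma \ref{smear} if $C_0$ is large. Write $u(t)=\calE+\re\sum_{j\ge1}c_jt^j$. Carath\'eodory's inequality gives $|c_j|\le2\calE(2\Lip\psi)^j$. Since $A[\psi]=\re c_1$, both claims follow.
\end{proof}

\section{Fluctuations with prescribed numbers of particles}\label{sec3}

In this section we prove a central limit theorem for $\bP_m$ and factorize $K_m$. Test functions are real and smooth on $\overline\Omega$. We write $\|f\|$ for the norm in $C^q(\overline\Omega)$, where $q$ is fixed and large. Let $\bE_m^f$ denote expectation for the probability measure proportional to $e^{\theta(f)}d\bP_m$.

\subsection{The Ward identity}
In this subsection we assume that
\begin{equation}\label{LB}
\log(m!K_m)\ge\frac b2n\log n-Cn .
\end{equation}
For $N=0$ this holds by \eqref{Ki}. The general case is deduced from the case $N=0$ in Lemma \ref{fact}.

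Since $\calE\ge0$ and $\Omega$ is bounded, \eqref{LB} gives $\log\bE_me^{b\calE/2}\le Cn$. By \eqref{Ebd} we have $|\theta(f)|\le\frac b8\calE+C\|f\|^2$. Consequently
\begin{equation}\label{mom}
\log\bE_m^fe^{b\calE/4}\le C(n+\|f\|^2).
\end{equation}

As $\xi_f(S_i)=0$, we can solve a Neumann problem on $S_i$ and extend the solution. This gives vector fields $\psi^i\in C_c^\infty(\Omega_i)$, linear in $f$ and with $\|\psi^i\|_{C^4}\le C\|f\|$, such that $\psi=\sum\psi^i/m_i$ satisfies
\begin{equation}\label{master}
\mu_m(\psi\cdot\nabla g)=\frac1b\,\xi_f(g)\qquad\text{for all smooth }g .
\end{equation}

\begin{lem}\label{ward}
Assume \eqref{LB}. There is a function $f^*$, linear in $f$, with $|f^*|\le C\|f\|\zeta$, such that $G_f=\Lambda[\psi]+X(f^*)$ satisfies $|G_f|\le C\|f\|\calE/n$ and
\begin{equation}\label{lap}
\log\bE_me^{\theta(f)}=\frac12v_f+\int_0^1\bE_m^{tf}G_f\,dt+O\Big(\frac{\|f\|^2}{\sqrt n}+\frac{\|f\|^3}n\Big).
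\end{equation}
In particular,
\begin{equation}\label{lap2}
\log\bE_me^{\theta(f)}=\frac12v_f+O\Big(\|f\|+\frac{\|f\|^2}{\sqrt n}+\frac{\|f\|^3}n\Big),\qquad \bE_m|\theta(f)|\le C\|f\| .
\end{equation}
\end{lem}

\begin{proof}
The function $V=\zeta_m-2U^{\mu_m}$ is smooth on $\overline\Omega$, and
$$\calH_m=\sum_{j\ne k}\log\frac1{|z_j-z_k|}+X(V)+I(\mu_m).$$
Write $X=\theta+\mu_m$ and use that $\nabla\zeta_m=0$ on $S$. We find
$$\frac d{dt}\Big|_{t=0}\calH_m\big((\id+t\psi)X\big)=A[\psi]+\theta(\Xi),$$
where
$$\Xi=\psi\cdot\nabla V-2\re\int[\psi](\cdot,w)\,d\mu_m(w)=\psi\cdot\nabla\zeta_m+\frac2bU^{\xi_f}.$$
The first expression shows that $\Xi$ is $C^1$, because $\nabla_z[\psi]=O(1/|z-w|)$. The second shows that $\Xi$ does not depend on $m$ and is smooth up to $\partial S$ from each side. It also shows that $f-b\Xi$ equals a constant $c_i$ on $S_i$. Put $f^*=f-b\Xi-c_i$ on $\Omega_i$. This function and its gradient vanish on $S$, so $|f^*|\le C\|f\|\zeta$. As $\theta(\Omega_i)=0$, we have $\theta(f)=b\theta(\Xi)+X(f^*)$. The bound for $G_f$ follows from Lemma \ref{harn} and \eqref{Ebd}.

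The integral $\int e^{\theta(g)-b\calH_m}dX$ is invariant under the substitution $\id+t\psi$. Differentiating in $t$ gives the Ward identity
$$\bE_m^g\big[\Lambda[\psi]-b\theta(\Xi)+X(\psi\cdot\nabla g)\big]=0 .$$
By \eqref{master}, this says that
$$\bE_m^g\theta(f)=\bE_m^gG_f+\frac1b\xi_f(g)+\bE_m^g\theta(\psi\cdot\nabla g).$$
Take $g=tf$ and integrate over $0\le t\le1$. The last term is estimated by \eqref{Ebd} and \eqref{mom}, which proves \eqref{lap}. The first part of \eqref{lap2} follows from \eqref{mom}. Applying it to $\pm f/\|f\|$ gives the second.
\end{proof}

\subsection{Factorization over the components}
Let $\theta_i=\theta|_{\Omega_i}$ and $\Gamma=\sum_{i\ne j}\langle\theta_i,\theta_j\rangle$. Then $\calH_m=\sum\calH^i_{m_i}+\Gamma$. With $\bP_\otimes=\prod\bP^i_{m_i}$, we therefore have
\begin{equation}\label{dens}
d\bP_m=\frac{e^{-b\Gamma}}{\gamma_m}\,d\bP_\otimes,\qquad \gamma_m=\frac{K_m}{\prod_iK^i_{m_i}} .
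\end{equation}

\begin{lem}\label{fact}
The bound \eqref{LB} holds, $c\le\gamma_m\le C$, and $\Gamma$ is tight under both $\bP_\otimes$ and $\bP_m$. Events of $\bP_\otimes$-probability $o(1)$ have $\bP_m$-probability $o(1)$.
\end{lem}

\begin{proof}
By Fourier expansion, a smooth kernel on $\overline\Omega_i\times\overline\Omega_j$ can be written as
\begin{equation}\label{four}
\sum_lc_lf_l(z)g_l(w),\qquad \|f_l\|,\|g_l\|\le1,\qquad\sum_l|c_l|^{1/2}<\infty .
\end{equation}
This applies to $\log|z-w|$ when $i\ne j$. So \eqref{lap2} for the potentials $Q_i$ gives $\bE_\otimes|\Gamma|^{1/2}\le C$. Thus $\gamma_m=\bE_\otimes e^{-b\Gamma}\ge c$, and \eqref{LB} follows from \eqref{Ki}. Now \eqref{lap2} is available for $\bP_m$. Hence $\bE_m|\Gamma|^{1/2}\le C$ and $\gamma_m^{-1}=\bE_me^{b\Gamma}\ge c$. The last claim follows from \eqref{dens} and the tightness under $\bP_m$.
\end{proof}

\subsection{The mean}
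As in \cite{LS,BBNY}, the free energy expansion determines the limit of $\Lambda[\psi]/n$.

\begin{lem}\label{iso}
Let $N=0$. With $\bP_n$-probability $1-o(1)$ we have $\calE\le Cn$ and $X(\zeta)\le Cn^{-1/20}$. For each vector field $\psi\in C_c^\infty(\Omega)$, we have $\Lambda[\psi]/n\to\varkappa\sigma(\dv\psi)$ in probability.
\end{lem}

\begin{proof}
The bound on $\calE$ follows from \eqref{mom}. Apply \eqref{Ebd} to a cutoff which equals $1$ off $S$ and $0$ at depth $n^{-1/4}$ inside $S$. This shows that $O(n^{3/4})$ particles lie outside $S$. By Lemma \ref{loc}, each contributes $O(n^{-4/5})$ to $X(\zeta)$.

Fix a small $t>0$ and put $\phi=\id+t\psi$. The measure $\phi\sigma$ is the equilibrium measure of a smooth potential $\tilde Q$ in our class. Indeed, extend $-2U^{\phi\sigma}$ smoothly from $\phi(S)$. The extension has positive Laplacian near $\phi(S)$, so its sum $\tilde\zeta$ with $2U^{\phi\sigma}$ is comparable to $\dist(\cdot,\phi(S))^2$ there. Farther out we modify $\tilde\zeta$ as in the construction of $Q_i$. In particular, $\tilde\zeta\circ\phi\le C_t\zeta$ on $\Omega$.

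Let $\tilde K_n$ be the analogue of $K_n$ for $\tilde Q$, with the integral taken over $\Omega^n$. The substitution $\phi$ and Lemma \ref{harn} give
$$\frac{\tilde K_n}{K_n}\ge\bE_n\exp\big(t\Lambda[\psi]-Ct^2\calE-C_tnX(\zeta)\big).$$
By Theorem A, the logarithm of the left side is at most
$$\varkappa n\sigma(\log J_\phi)+o(n)=\varkappa tn\sigma(\dv\psi)+O(t^2n)+o(n).$$
Let $\eps>0$. On the event in the first claim, Markov's inequality bounds the probability that $\Lambda[\psi]/n>\varkappa\sigma(\dv\psi)+\eps$ by $\exp(-t\eps n+Ct^2n+o(n))$. This tends to zero if $t$ is small. Replacing $\psi$ by $-\psi$ finishes the proof.
\end{proof}

\begin{prop}\label{clt}
Uniformly for $f$ in a bounded subset of a finite-dimensional space,
$$\log\bE_me^{\theta(f)}=e_f+\tfrac12v_f+o(1).$$
Moreover, $\gamma_m$ converges to a constant $\gamma_\infty\in(0,\infty)$.
\end{prop}

\begin{proof}
The variable $\Lambda[\psi]$ in Lemma \ref{ward} is the sum of the one-component variables $\Lambda^i[\psi^i]/m_i$ and of cross terms. The cross terms are $O(1/n)$ in probability, by \eqref{four} and \eqref{lap2}. So Lemma \ref{iso} shows that $G_f-\varkappa\mu_m(\dv\psi)\to0$ in $\bP_\otimes$-probability. By Lemma \ref{fact} the same holds under $\bP_m$.

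Restricting \eqref{master} to the interior of $S$ gives
$$\mu_m(\dv\psi)+\mu_m(\psi\cdot\nabla L)=\frac1b\int_S\Delta f\,dA .$$
Using \eqref{master} with $g=L$, we obtain $\varkappa\mu_m(\dv\psi)=e_f$. By \eqref{mom}, $G_f$ is bounded in $L^4(\bP_m)$, so $G_f\to e_f$ in $L^2(\bP_m)$. By \eqref{lap2}, the densities of the tilted measures in \eqref{lap} are bounded in $L^2(\bP_m)$. Hence $\bE_m^{tf}G_f\to e_f$ uniformly for $0\le t\le1$, and the first claim follows. It is uniform as stated because $G_f$ is linear in $f$.

Applied to the $Q_i$, the first claim shows that any finite family of variables $\theta_i(f)$ converges jointly in law under $\bP_\otimes$. The tails of the series \eqref{four} are uniformly small in probability, so $\Gamma$ converges in law to some $\Gamma_\infty$. By Lemma \ref{fact},
$$\bE_\otimes\big[e^{-b\Gamma};|\Gamma|>R\big]=\gamma_m\bP_m(|\Gamma|>R)$$
tends to zero as $R\to\infty$, uniformly in $m$. Thus $\gamma_m\to\bE e^{-b\Gamma_\infty}$.
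\end{proof}

\section{Adding and removing a particle}\label{sec4}

In this section the droplet is connected. We write $\rho=\Delta Q$, and $\sfr$ for the remainder in \eqref{Ki}. We prove the following.

\begin{prop}\label{one}
As $n\to\infty$, $\sfr(n+1)-\sfr(n)\to0$.
\end{prop}

Fix a sign $s=\pm1$, where $s=1$ corresponds to adding particles and $s=-1$ to removing them. We use the parameters
$$k=\lfloor n^{0.97}\rfloor,\quad\lambda=(\log n)^{2/3},\quad\ell=\lambda\ell_0,\quad D=n^{0.01}\ell_0,\quad\eps=n^{-0.02}\log^2n,\quad\eta=n^{-30}.$$

\subsection{Transport maps}
Fix a disc $B$ of radius $r_0$ whose concentric triple lies in the interior of $S$. Points $c\in B$ are called \emph{sites}. Let $\nu$ be a smooth radial probability density with support in the unit disc, and put
$$\nu_{c,r}(z)=r^{-2}\nu\Big(\frac{z-c}r\Big),\qquad\nu_c=\nu_{c,\ell},\qquad w_c(z)=\frac1{n(\ell+|z-c|)^2}.$$
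A set $\mathcal I$ of at most $k$ sites is \emph{separated} if their mutual distances are at least $D$. We then put
$$\mu_{\mathcal I}=n\sigma+s\sum_{c\in\mathcal I}\nu_c,\qquad w_{\mathcal I}=\sum_{c\in\mathcal I}w_c,$$
and write $c$ in place of $\{c\}$ for a single site. For any $z$, the sum of $|z-c|^{-2}$ over all sites of $\mathcal I$ except the nearest is $O(D^{-2}\log n)$. In particular, $w_{\mathcal I}\le C\lambda^{-2}$.

\begin{lem}\label{maps}
There are vector fields $\psi_c\in C^\infty_c(\Omega)$ and, for separated $\mathcal I$, diffeomorphisms $\phi_{\mathcal I}$ equal to the identity outside a compact subset of $\Omega$, with the following properties on $\Omega$.
\begin{enumerate}
\item[(i)] $\phi_{\mathcal I}\mu_{\mathcal I}=(n+s|\mathcal I|)\sigma$ and $\zeta\circ\phi_{\mathcal I}=(1+O(|\mathcal I|/n))\zeta$.
\item[(ii)] $\nabla\phi_{\mathcal I}=\Id+\sum_{c\in\mathcal I}\nabla\psi_c+O(w_{\mathcal I}^2)$, $|\nabla\psi_c|\le Cw_c$, and $|\nabla^2\psi_c|+|\nabla^2\phi_{\mathcal I}|\le n$.
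\item[(iii)] $|\phi_c(z)-z|\le C(\ell+|z-c|)w_c(z)$ and $\nabla\phi_c^{-1}=\Id-\nabla\psi_c+O(w_c^2)$.
\item[(iv)] $\nabla\psi_c(z)=\frac s{n\rho(z)}\mathsf K(z-c)+O\big(\frac1{n|z-c|}\big)$, where convolution with $\mathsf K$ is of weak type $(1,1)$, uniformly in $n$.
\end{enumerate}
\end{lem}

\begin{proof}
We use Moser's flow construction \cite{M}: each bump is first dilated to radius $r_0$ and then spread over $S$. For $\log(\ell/r_0)\le t\le0$ put
$$r_t=r_0e^t,\qquad\nu_c^t=\nu_{c,r_t},\qquad E_c^t(z)=(z-c)\nu_c^t(z).$$
For $0<t\le1$ put $r_t=r_0$, $\nu_c^t=(1-t)\nu_{c,r_0}+t\rho$, and $E_c^t=E_c$. Here $E_c$ solves $\dv E_c=\nu_{c,r_0}-\rho$ in $S$ and is tangent to $\partial S$. It is obtained from a Neumann problem and extended to a field in $C_c^\infty(\Omega)$, with bounds uniform in $c$. In both ranges, $\partial_t\nu_c^t+\dv E_c^t=0$ in $S$. Define
$$\rho_t=n\rho+s\sum_{c\in\mathcal I}\nu_c^t,\qquad v_t=\frac s{\rho_t}\sum_{c\in\mathcal I}E_c^t,\qquad\psi_c=\frac s{n\rho}\int E_c^t\,dt .$$
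Let $\phi^t$ be the flow of $v_t$, started at $t=\log(\ell/r_0)$, and let $\phi_{\mathcal I}=\phi^1$. The flow preserves $S$, and the continuity equation gives the first part of (i). Outside $S$ the flow acts only for $t>0$. There $|E_c\cdot\nabla\zeta|\le C\zeta$ by tangency, which gives the second part.

Put $p_t(z)=(nr_t^2)^{-1}\#\{c\in\mathcal I:|z-c|\le3r_t\}$ for $t\le0$, and $p_t=|\mathcal I|/n$ for $t>0$. Then $p_t\le Cw_{\mathcal I}$ and $\int p_t\,dt\le Cw_{\mathcal I}$. Also
$$|\nabla^jv_t(z')|\le Cr_t^{1-j}p_t(z),\qquad |z'-z|\le r_t,\quad j=0,1,2 .$$
As long as $|\phi^t(z)-z|\le r_t$, we get
$$|\phi^t(z)-z|\le C\int^tr_up_u(z)\,du\le Cr_tw_{\mathcal I}(z)<r_t .$$
So this bound holds for all $t$. It follows that
$$\nabla v_t(\phi^t(z))=\sum_{c\in\mathcal I}\nabla\Big(\frac{sE_c^t}{n\rho}\Big)(z)+O\big(p_t(z)w_{\mathcal I}(z)\big).$$
Integrating the equation $\partial_t\nabla\phi^t=(\nabla v_t\circ\phi^t)\nabla\phi^t$ and its derivative gives (ii); the second derivatives are in fact $O(1/\ell)$.

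For a single site, $\int r_tp_t\,dt\le C(\ell+|z-c|)w_c$ and $|\nabla^2\psi_c|\le Cw_c/(\ell+|z-c|)$. Together with (ii), these give (iii).

Finally, the formula in (iv) holds with
$$\mathsf K(z)=\int_\ell^{r_0}r^{-2}\,\mathsf k(z/r)\,\frac{dr}r,\qquad\mathsf k=\nabla(z\nu(z)).$$
Since $\mathsf k$ is smooth, compactly supported and of mean zero, we have $|\widehat{\mathsf K}|\le C$ and $|\nabla\mathsf K(z)|\le C|z|^{-3}$. The Calder\'on--Zygmund theorem \cite[Chapter II]{St} gives the weak type bound.
\end{proof}

\subsection{The cost of a deformation}
Let $Y$ be a configuration of at most $2n$ points in $\Omega$, with mutual distances at least $n^{-5}$. Let $\mu\ge0$ be a measure on $S$ of the same mass, with density $O(n)$. To the pair $(Y,\mu)$ we associate
$$h=U^{Y^\eta-\mu},\qquad e=|\nabla h|^2dA+Y,\qquad \sfS=-b\Big(\nabla h\otimes\nabla h-\frac12|\nabla h|^2\Id\Big)dA+\varkappa\,\Id\,Y .$$
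Note that $|\sfS|\le Ce$. We define $\Lambda[\psi]$ as before, using $Y$ and $Y-\mu$, and we put
$$\calJ(\phi;Y,\mu)=-b\big[F(\phi Y,\phi\mu)-F(Y,\mu)\big]+Y(\log J_\phi).$$

\begin{lem}\label{cost}
Let $\phi=\id+\psi$, where $\psi\in C_c^\infty(\Omega)$, $|\nabla\psi|\le\frac1{10}$ and $|\nabla^2\psi|\le Cn$. Then
\begin{align}
\calJ(\phi;Y,\mu)&=\int\nabla\psi:d\sfS+O\Big(\int|\nabla\psi|^2de+n^{-10}\|\psi\|_{C^2}\Big),\label{c1}\\
\Lambda[\psi]&=\int\nabla\psi:d\sfS+O\big(n^{-10}\|\psi\|_{C^2}\big),\label{c2}\\
\big\|\nabla\big(U^{\phi(Y^\eta-\mu)}\circ\phi-h\big)\big\|_2^2&\le C\int|\nabla\psi|^2de .\label{c3}
\end{align}
\end{lem}

\begin{proof}
Put $\vartheta=Y^\eta-\mu$. The change in $F$ is the integral of $-\log|[\phi]|$ against $(Y-\mu)^{\otimes2}$ off the diagonal. The difference $I(\phi\vartheta)-I(\vartheta)$ is the integral of the same kernel against $\vartheta^{\otimes2}$. The gradient of the kernel is $O(\|\psi\|_{C^2}/|z-w|)$. So smearing changes the off-diagonal terms by $O(n^7\eta\|\psi\|_{C^2})$ in total.

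For $z,w\in B(y,\eta)$ we have
$$[\phi](z,w)=\partial\phi(y)+\bar\partial\phi(y)\frac{\bar z-\bar w}{z-w}+O(\eta\|\psi\|_{C^2}).$$
The direction of $z-w$ is uniformly distributed under $\delta_y^\eta\otimes\delta_y^\eta$. By the mean value property, the average of $\log|[\phi]|$ is therefore $\log|\partial\phi(y)|+O(\eta\|\psi\|_{C^2})$. Hence
$$F(\phi Y,\phi\mu)-F(Y,\mu)=I(\phi\vartheta)-I(\vartheta)+Y(\log|\partial\phi|)+O(n^{-10}\|\psi\|_{C^2}).$$
Also $\log J_\phi-b\log|\partial\phi|=\varkappa\dv\psi+O(|\nabla\psi|^2)$.

Let $h^\phi=U^{\phi\vartheta}\circ\phi$ and $\mathsf A=J_\phi(\nabla\phi)^{-1}(\nabla\phi)^{-T}$. By \eqref{dir} and a change of variables,
$$\int\mathsf A\nabla h^\phi\cdot\nabla u\,dA=\int\nabla h\cdot\nabla u\,dA$$
for all $u$ with finite Dirichlet integral. The choice $u=h^\phi-h$ gives \eqref{c3}, since $\Id-\mathsf A=O(|\nabla\psi|)$. The choices $u=h^\phi$ and $u=h$ give
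$$2I(\phi\vartheta)-2I(\vartheta)=\int\nabla(h^\phi-h)\cdot\nabla h\,dA=\int(\Id-\mathsf A)\nabla h^\phi\cdot\nabla h\,dA .$$
By \eqref{c3}, we may replace $h^\phi$ by $h$ in the last integral, with an error $O(\int|\nabla\psi|^2de)$. Since $\Id-\mathsf A=\nabla\psi+\nabla\psi^T-(\dv\psi)\Id+O(|\nabla\psi|^2)$, we obtain \eqref{c1}. Applying \eqref{c1} to $t\psi$ and letting $t\to0$ gives \eqref{c2}.
\end{proof}

\subsection{Moves and their weights}
A \emph{move} is a triple $(X,c,x)$, where $X\in\Omega^n$, $c\in B$ and $x\in\supp\nu_c$. If $s=-1$, we require $x$ to be a point of $X$. The move produces the configuration $Y=X+s\delta_x$. With $u_c=\nu_c/(n\rho)$, define measures in the variable $x$ by
$$(\pi_c,\pi_c^*)=(u_c\,dA,\ u_cY)\quad\text{if }s=1,\qquad(\pi_c,\pi_c^*)=(\nu_cX,\ \nu_c\,dA)\quad\text{if }s=-1 .$$
Recall that $dX$ and $dY$ include the factorials. By symmetry in the particles, every nonnegative function $G$ of the move satisfies
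\begin{equation}\label{mecke}
\int dX\int G\,d\pi_c=\int dY\int G\,d\pi_c^* .
\end{equation}

Given moves $(X,c,x_c)$ at the sites of a separated set $\mathcal I$, put $Y_{\mathcal I}=X+s\sum\delta_{x_c}$ and
$$\Phi_{\mathcal I}=-b\big[F(Y_{\mathcal I},\mu_{\mathcal I})-F(X,n\sigma)\big]+\calJ(\phi_{\mathcal I};Y_{\mathcal I},\mu_{\mathcal I}).$$
By Lemma \ref{maps}(i),
\begin{equation}\label{weight}
e^{-b\calH_{n+s|\mathcal I|}(\phi_{\mathcal I}Y_{\mathcal I})}\prod_{y\in Y_{\mathcal I}}J_{\phi_{\mathcal I}}(y)=\exp\big(-b\calH_n(X)+\Phi_{\mathcal I}+O(|\mathcal I|X(\zeta))\big).
\end{equation}

\begin{defn}
A move is \emph{good} if the following hold, with $h$ and $e$ associated to $(Y,\mu_c)$.
\begin{enumerate}
\item[(G1)] Mutual distances in $X$ and in $Y$ are at least $n^{-5}$, $X(\zeta)\le n^{-1/30}$, and $\|\nabla h\|_2^2\le n\log^2n$.
\item[(G2)] $\int w_c^2\,de\le(\log n)^{-1/4}$.
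\item[(G3)] $Y(u_c)\le1+\lambda^{-1/3}$.
\item[(G4)] $\Phi_c\le\frac{sb}2\log n+(\log n)^{5/6}$.
\end{enumerate}
We put $W_c(X)=\int_{\mathrm{good}}e^{\Phi_c}d\pi_c$, and we let $W(X)$ be the area average of $W_c(X)$ over $c\in B$.
\end{defn}

If there is a good move at $c$, then $\pi_c$ has mass $O(n^{-s})$; for $s=-1$ this follows from (G3). Hence
\begin{equation}\label{Wbd}
W_c\le Mn^{-s\varkappa},\qquad M=C\exp\big((\log n)^{5/6}\big)=n^{o(1)}.
\end{equation}

\subsection{One move}
We first show that good moves account for almost all of $K_{n+s}$.

\begin{lem}\label{single}
We have $K_{n+s}/K_n\le(1+o(1))\,\bE_nW$.
\end{lem}

\begin{proof}
Let $X'$ have law $\bP_{n+s}$ and put $Y=\phi_c^{-1}X'$. By \eqref{mecke}, \eqref{weight} and (G1),
$$K_n\,\bE_nW_c=(1+o(1))\,K_{n+s}\,\bE_{n+s}\big[\pi_c^*(\mathrm{good})\big].$$
By Lemmas \ref{loc} and \ref{iso}, with probability $1-o(1)$ the mutual distances in $X'$ are at least $(n+s)^{-4}$, $X'(\zeta)\le Cn^{-1/20}$, and $\calE\le Cn$. Fix such an $X'$. It suffices to show that $\pi_c^*(\mathrm{good})\ge1-o(1)$ for all $c$ outside a set of area $o(1)$, uniformly in $X'$.

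\smallskip
\emph{Step 1: choice of the site.} Let $\mu'=(n+s)\sigma$, let $h',e',\Lambda'$ be associated to $(X',\mu')$, and let $h_0=U^{X'^{\ell_0}-\mu'}$. By Lemma \ref{smear}, $e'(\C)\le Cn\log n$ and $\|\nabla h_0\|_2^2\le Cn$. We claim that, outside a set of sites of area $o(1)$,
\begin{equation}\label{site}
\int w_c^2\,de'\le(\log n)^{-3/10},\qquad\int_{B(c,12\ell)}|\nabla h_0|^2dA\le\lambda^2\log\lambda,\qquad|\Lambda'[\psi_c]|\le\lambda .
\end{equation}
The first two quantities have averages $O(\lambda^{-2}\log n)=O((\log n)^{-1/3})$ and $O(\lambda^2)$ over $c$, so Markov's inequality applies.

For the third, Lemma \ref{harn} gives $|\Lambda'[\psi]|\le Cn\|\nabla\psi\|_\infty$ for all $\psi\in C_c^\infty(\Omega)$. By the Hahn--Banach and Riesz theorems, $\Lambda'[\psi]=\int\nabla\psi:d\mathsf M$ for a matrix-valued measure $\mathsf M$ on $\overline\Omega$ of total variation $O(n)$. Now insert Lemma \ref{maps}(iv). As a function of $c$, the main term is a convolution of $\mathsf K$ with a measure of bounded total variation, and the error term is bounded in $L^1(B)$. So $|\Lambda'[\psi_c]|>\lambda$ only on a set of area $O(1/\lambda)$.

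Fix $c$ satisfying \eqref{site}. Apply \eqref{dir} to $X'^{\ell_0}-\mu'$ and a cutoff between $B(y,2r)$ and $B(y,3r)$. This gives
\begin{equation}\label{number}
X'(B(y,r))\le C\big(nr^2+\lambda\sqrt{\log\lambda}\big),\qquad y\in B(c,3\ell),\quad\ell_0\le r\le3\ell .
\end{equation}

\smallskip
\emph{Step 2: conditions (G1) and (G2).} Put $\tilde h=U^{\phi_c^{-1}(X'^\eta-\mu')}$. By \eqref{c3} and \eqref{site},
\begin{equation}\label{close}
\|\nabla(\tilde h\circ\phi_c^{-1}-h')\|_2^2\le C(\log n)^{-3/10}.
\end{equation}
The difference $h-\tilde h$ is a sum over $y\in Y$ of potentials of measures of mass zero, supported in $B(y,2\eta)$, with densities $O(\eta^{-2})$. The gradient of each term is $O(\eta/(\eta+|z-y|)^2)$. It has $L^2$-norm $O(1)$, and $L^2$-norm $O(n^{-24})$ outside $B(y,n^{-6})$. These discs are disjoint, so
$$\|\nabla(h-\tilde h)\|_2^2\le Cn,\qquad\int w_c^2|\nabla(h-\tilde h)|^2dA\le CY(w_c^2)+O(n^{-10}).$$
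We have $w_c\le1$, and $w_c\circ\phi_c$ is comparable to $w_c$ by Lemma \ref{maps}(iii). Hence $\|\nabla h\|_2^2\le Cn\log n$ and $\int w_c^2de\le C(\log n)^{-3/10}$. This proves (G2). It also proves (G1), except when $s=-1$ and $x$ is within $n^{-5}$ of $Y$. Such $x$ have $\nu_c$-measure $o(1)$.

\smallskip
\emph{Step 3: condition (G3).} The function $u=u_c\circ\phi_c^{-1}$ is supported in $B(c,2\ell)$ and has Lipschitz constant $O(\lambda^{-2}\ell^{-1})$. By \eqref{dir} and \eqref{site}, $(X'^{\ell_0}-\mu')(u)=O(\lambda^{-1}\sqrt{\log\lambda})$. By \eqref{number}, $(X'-X'^{\ell_0})(u)=O(\lambda^{-1})$. Since $\mu_c(u_c)=1+O(\lambda^{-2})$, we obtain
$$Y(u_c)=1+O(\lambda^{-1/2}).$$
This proves (G3). It also shows that $\pi_c^*$ has mass $1+o(1)$ for both signs.

\smallskip
\emph{Step 4: condition (G4).} By \eqref{c1}, \eqref{c2}, Lemma \ref{maps}(iii) and \eqref{site},
$$\calJ(\phi_c;Y,\mu_c)=-\calJ(\phi_c^{-1};X',\mu')=\Lambda'[\psi_c]+o(1)=O(\lambda).$$
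Let $P$ be the potential of the system without the particle $x$. That is, $P=U^{X-n\sigma}$ if $s=1$ and $P=U^{Y-\mu_c}$ if $s=-1$. Expanding the square gives
$$F(Y,\mu_c)-F(X,n\sigma)=s\big\{2P(x)-2\nu_c(P)-2U^{\nu_c}(x)+I(\nu_c)\big\}.$$
Both $U^{\nu_c}(x)$ and $I(\nu_c)$ equal $\log\frac1\ell+O(1)$. Put $\varrho=\delta_x^{\ell_0}-\nu_c$ and $f_0=U^{\delta_0-\delta_0^{\ell_0}}$. Then $f_0\ge0$, $\supp f_0\subset\overline{B}(0,\ell_0)$ and $\int f_0\,dA\le C/n$. We obtain
\begin{equation}\label{Phi}
\Phi_c=\frac{sb}2\log n-2bs\Big(\varrho(P)+\sum_yf_0(x-y)\Big)+O(\lambda),
\end{equation}
where $y$ runs over the particles of the system without $x$.

We claim that $\varrho(P)=O(\lambda\log\lambda)$ for all $x\in\supp\nu_c$. Since $\varrho(U^{\delta_x-\nu_c})=O(\log\lambda)$, it suffices to bound $\varrho(U^{Y-\mu_c})$. This equals $\varrho(\tilde h)+o(1)$, because $U^\varrho$ has Lipschitz constant $O(n)$.

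The measure $\varrho'=\phi_c\varrho$ has mass zero, is supported in $B(c,3\ell)$, and has energy $O(\log\lambda)$. Given a function $g$ on this disc, extend it by reflection in the boundary circle and apply \eqref{dir}. This gives
$$|\varrho'(g)|\le C\sqrt{\log\lambda}\,\|\nabla g\|_{L^2(B(c,3\ell))}.$$
By \eqref{close} and \eqref{site} we get $\varrho(\tilde h)=\varrho'(h')+O(\sqrt{\log\lambda})$ and $\varrho'(h_0)=O(\lambda\log\lambda)$. Finally, $0\le h'-h_0\le\sum_{z\in X'}f_0(\cdot-z)$. So, by \eqref{number},
$$|\varrho'(h'-h_0)|\le CX'(B(\phi_c(x),3\ell_0))+C\lambda^{-2}X'(B(c,3\ell))=O(\lambda\log\lambda).$$
The claim follows.

If $s=1$, the sum in \eqref{Phi} has the favourable sign, and (G4) holds for all $x$ in question. If $s=-1$, the integral of the sum against $\nu_c$ is at most $C\lambda^{-2}Y(B(c,2\ell))\le C$. So the sum is at most $\lambda$, and (G4) holds, outside a set of $\nu_c$-measure $O(1/\lambda)$. In both cases $\pi_c^*(\mathrm{good})\ge1-o(1)$.
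\end{proof}

\subsection{Many moves}
Next we show that good moves at separated sites are almost independent.

\begin{lem}\label{add}
If good moves $(X,c_i,x_i)$ are given at the sites of a separated set $\mathcal I=\{c_1,\dots,c_k\}$, then $\Phi_{\mathcal I}=\sum_i\Phi_{c_i}+o(k)$, uniformly.
\end{lem}

\begin{proof}
An index $i$ refers to the $i$th single move, and an index $\mathcal I$ to $(Y_{\mathcal I},\mu_{\mathcal I})$. Put $\alpha_i=\delta_{x_i}-\nu_{c_i}$. The difference $F(Y_{\mathcal I},\mu_{\mathcal I})-F(X,n\sigma)$ equals the sum of the corresponding differences for the single moves, plus $\sum_{i\ne j}\langle\alpha_i,\alpha_j\rangle$. Each $\alpha_i$ has mass zero, so $|\langle\alpha_i,\alpha_j\rangle|\le C\ell^2|c_i-c_j|^{-2}$. The extra sum is therefore $O(k\ell^2D^{-2}\log n)=o(k)$.

It remains to treat $\calJ$. Mutual distances in $Y_{\mathcal I}$ are at least $n^{-5}$. By \eqref{c1}, Lemma \ref{maps}(ii) and (G2),
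\begin{equation}\label{diffJ}
\calJ_{\mathcal I}-\sum_i\calJ_i=\sum_i\int\nabla\psi_i:(d\sfS_{\mathcal I}-d\sfS_i)+O\Big(\int_\Omega w_{\mathcal I}^2\,de_{\mathcal I}\Big)+o(k).
\end{equation}
Write $h_X=U^{X^\eta-n\sigma}$ and $g_i=U^{\delta^\eta_{x_i}-\nu_{c_i}}$. Then $h_i=h_X+sg_i$ and $h_{\mathcal I}=h_X+s\sum g_i$. We have $\|\nabla g_i\|_2^2\le C\log n$, and $|\nabla g_i|\le C\ell|z-c_i|^{-2}$ for $|z-c_i|\ge2\ell$. Divide $\Omega$ into the Voronoi cells $V_l$ of the sites. On $V_l$,
\begin{equation}\label{far}
\sum_{j\ne l}w_j\le C\eps,\qquad\sum_{j\ne l}|\nabla g_j|\le C\sqrt n\,\eps,\qquad Y_{\mathcal I}=Y_l .
\end{equation}
By (G1), the function $G=|\nabla h_X|+\sum|\nabla g_j|$ thus satisfies $\|G\|_{L^2(\Omega)}\le C\sqrt n\log n$. Also $\int w_l^2dA\le C/n$. Using (G2) and \eqref{far},
$$\int_\Omega w_{\mathcal I}^2\,de_{\mathcal I}\le C\sum_l\int_{V_l}w_l^2\,de_l+Ck\eps^2+C\eps^2n\log^2n=o(k).$$

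In the first sum in \eqref{diffJ}, the point masses contribute at most $C\sum_{i\ne j}w_i(x_j)\le Ck\eps$. The remaining part is at most
$$C\int_\Omega G\sum_{i\ne j}w_i|\nabla g_j|\,dA .$$
On $V_l$ the double sum is at most $C\eps(\sqrt n\,w_l+|\nabla g_l|+\sqrt n\,\eps)$. Its norm in $L^2(\Omega)$ is therefore $O(\eps\sqrt{k\log n}+\sqrt n\,\eps^2)$. By the Cauchy--Schwarz inequality the integral is
$$O\big(\eps\sqrt{nk}\log^{3/2}n+n\eps^2\log n\big)=n^{0.965+o(1)}=o(k).\qedhere$$
\end{proof}

\begin{lem}\label{many}
We have $\bE_n\big[W^k;\ W\ge n^{-s\varkappa}/M\big]\le e^{o(k)}K_{n+sk}/K_n$.
\end{lem}

\begin{proof}
Fix a separated set $\mathcal I=\{c_1,\dots,c_k\}$. The supports of the $\nu_{c_i}$ are disjoint, so \eqref{mecke} can be applied at each site. With Lemma \ref{add} and \eqref{weight}, this gives
$$K_n\,\bE_n\prod_iW_{c_i}\le e^{o(k)}\int dY\,e^{-b\calH_{n+sk}(\phi_{\mathcal I}Y)}\prod_{y\in Y}J_{\phi_{\mathcal I}}(y)\int_{\mathrm{good}}\prod_id\pi^*_{c_i}.$$
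By (G3), the inner integral is at most $(1+\lambda^{-1/3})^k$. The substitution $\phi_{\mathcal I}$ then bounds the right side by $e^{o(k)}K_{n+sk}$.

Now integrate over all separated $k$-tuples, with respect to normalized area measure on $B^k$. Suppose that $W(X)\ge n^{-s\varkappa}/M$. Then $W_c(X)\le M^2W(X)$ by \eqref{Wbd}. Choose the sites one at a time. At each step, the discs of radius $D$ about the previous sites carry a proportion at most $CM^2kD^2=o(1)$ of the integral of $W_c(X)$. So the integral of $\prod W_{c_i}(X)$ over separated tuples is at least $((1-o(1))W(X))^k$.
\end{proof}

\subsection{Conclusion of the proof}
By Lemmas \ref{single} and \ref{many} and H\"older's inequality,
$$\frac{K_{n+s}}{K_n}\le(1+o(1))\Big(\frac{K_{n+sk}}{K_n}\Big)^{1/k}+o(n^{-s\varkappa}).$$
Since $n^{24/25}=o(k)$ and $k=o(n)$, the expansion \eqref{Ki} gives
$$\frac1k\log\frac{K_{n+sk}}{K_n}=s\big(-\varkappa(\log n+1+\sigma(L))+c_\beta+1\big)+o(1).$$
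The quantity $\log(K_{n+s}/K_n)$ equals the same expression plus $\sfr(n+s)-\sfr(n)$. Hence $\sfr(n+s)-\sfr(n)\le o(1)$. For $s=1$ this bounds the increments of $\sfr$ from above, and for $s=-1$ it bounds them from below. Proposition \ref{one} is proved. \qed

\section{Proofs of the main results}\label{sec5}

We return to a general droplet and sum over the possible values of $\mathbf n$.

\subsection{The contribution of one value}
Let $m$ be admissible, and put $a=m-n\tau$ and $\sigma^a=\sum a_i\sigma_i$. We apply Proposition \ref{one} to each $Q_i$ and use \eqref{Ki}, \eqref{dens} and Proposition \ref{clt}. Since $\sum a_i=0$, the result is
\begin{equation}\label{Km}
\log K_m=\mathcal K_n-\varkappa\sigma^a(L)+o(1+|a|),
\end{equation}
where
$$\mathcal K_n=\log\gamma_\infty-\varkappa n(\log n+\sigma(L))+(c_\beta+1)n+\sum_i\sfr_i(\lfloor n\tau_i\rfloor).$$

Let $f$ be as in Theorem \ref{main}, with $\eps_0$ so small that $f$ is smooth on $\overline\Omega$. The function
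$$g_a=2U^{\sigma^a}-\sum_i\frac{a_i}{\tau_i}\zeta\1_{\Omega_i}$$
is smooth on $\overline\Omega$, since on $\Omega_i$ it differs from $-a_iQ_i$ by a harmonic function. It is linear in $a$. On the event $\mathbf n=m$, \eqref{split} gives
$$H_n=n^2I_Q+\calH_m+\theta(g_a)+I(\sigma^a),\qquad\fluct_nf=\theta(f)+\sigma^a(f).$$
Therefore the quantity
$$T_m(f):=\frac{Z_n\,\mathbb E_n[e^{\fluct_nf};\ \mathbf n=m]}{n!\,\exp(-bn^2I_Q+\mathcal K_n)}$$
satisfies
\begin{equation}\label{Tm}
\log T_m(f)=-\varkappa\sigma^a(L)-bI(\sigma^a)+\sigma^a(f)+\log\bE_me^{\theta(f-bg_a)}+o(1+|a|).
\end{equation}

On $S$ we have $g_a=2U^{\sigma^a}$. So $\xi_{g_a}=\sigma^a-\omega_a$ and $\int_S\Delta g_a\,dA=0$. Moreover $\langle\omega_a,\sigma^a-\omega_a\rangle=0$, since $U^{\omega_a}$ is constant on each $S_i$. From \eqref{ev} we get
\begin{align*}
e_{f-bg_a}&=e_f+\varkappa(\sigma^a-\omega_a)(L),\\
\tfrac12v_{f-bg_a}&=\tfrac12v_f-(\sigma^a-\omega_a)(f)+bI(\sigma^a)-bI(\omega_a).
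\end{align*}
For bounded $a$, Proposition \ref{clt} and \eqref{Tm} now give
\begin{equation}\label{local}
\log T_m(f)=e_f+\tfrac12v_f-bI(\omega_a)-\varkappa\omega_a(L)+\omega_a(f)+o(1).
\end{equation}
For all admissible $m$ we use \eqref{lap2} instead. Since $|a|\le n^{3/4}$, it gives
\begin{equation}\label{tail}
\log T_m(f)\le-bI(\omega_a)+C(1+|a|)+o(|a|^2)\le C-c|a|^2 .
\end{equation}

\subsection{Summation}
Suppose that $X\in\Omega^n$ and $|\mathbf n-n\tau|>n^{3/4}$. Lemma \ref{smear}, applied to $\mu=n\sigma$ and the functions $\1_{\Omega_i}$, shows that $F(X,n\sigma)\ge cn^{3/2}$. So the $m$ which are not admissible contribute at most $\exp(-cn^{3/2}+Cn\log n)$ to $\sum T_m(f)$. By Lemma \ref{loc}, the configurations outside $\Omega^n$ contribute a proportion $o(1)$ of $\mathbb E_ne^{\fluct_nf}$. The numbers $\Theta_n(f)$ are bounded away from $0$ and $\infty$. Summing \eqref{local} with the help of \eqref{tail}, we arrive at
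\begin{equation}\label{final}
Z_n\,\mathbb E_ne^{\fluct_nf}=(1+o(1))\,n!\,e^{-bn^2I_Q+\mathcal K_n}\,e^{e_f+v_f/2}\,\Theta_n(f).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{counts}]
The theorem follows on dividing \eqref{final} by the same formula with $f=0$. The first claim of the corollary follows from \eqref{local}, \eqref{tail} and \eqref{final} with $f=0$. For the second, \eqref{local} shows that for every real $t$ the conditional Laplace transform $T_m(tf)/T_m(0)$ equals $\exp(t\omega_a(f)+te_f+t^2v_f/2+o(1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{incr}]
Comparing \eqref{final} for $f=0$ with \eqref{FE}, we obtain
$$R_n=\log\Theta_n(0)+\log\gamma_\infty+\log\frac{n!\,e^n}{n^n}+\sum_i\sfr_i(\lfloor n\tau_i\rfloor)+o(1).$$
The increments of the third term tend to zero by Stirling's formula. Those of the sum tend to zero by Proposition \ref{one}.
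\end{proof}

\begin{thebibliography}{99}

\bibitem{A} Ameur, Y., \textit{A localization theorem for the planar Coulomb gas in an external field}, Electron. J. Probab. \textbf{26} (2021).

\bibitem{ACC} Ameur, Y., Charlier, C., Cronvall, J., \textit{The two-dimensional Coulomb gas: fluctuations through a spectral gap}, Arch. Ration. Mech. Anal. \textbf{249} (2025), article 63; arXiv:2210.13959.

\bibitem{ACC2} Ameur, Y., Charlier, C., Cronvall, J., \textit{Free energy and fluctuations in the random normal matrix model with spectral gaps}, Constr. Approx. (2025); arXiv:2312.13904.

\bibitem{AC} Ameur, Y., Cronvall, J., \textit{On fluctuations of Coulomb systems and universality of the Heine distribution}, arXiv:2411.10288.

\bibitem{AHM} Ameur, Y., Hedenmalm, H., Makarov, N., \textit{Random normal matrices and Ward identities}, Ann. Probab. \textbf{43} (2015), 1157--1201.

\bibitem{BBNY} Bauerschmidt, R., Bourgade, P., Nikula, M., Yau, H.-T., \textit{The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem}, Adv. Theor. Math. Phys. \textbf{23} (2019), 841--1002.

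\bibitem{BG} Borot, G., Guionnet, A., \textit{Asymptotic expansion of $\beta$ matrix models in the multi-cut regime}, Forum Math. Sigma \textbf{12} (2024).

\bibitem{By} Byun, S.-S., \textit{Anomalous free energy expansions of planar Coulomb gases: multi-component and conformal singularity}, arXiv:2508.00316.

\bibitem{G} Ginibre, J., \textit{Rigorous lower bound on the compressibility of a classical system}, Phys. Lett. A \textbf{24} (1967), 223--224.

\bibitem{LS} Lebl\'e, T., Serfaty, S., \textit{Fluctuations of two dimensional Coulomb gases}, Geom. Funct. Anal. \textbf{28} (2018), 443--508.

\bibitem{M} Moser, J., \textit{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{No} Noda, K., \textit{Two-dimensional Coulomb gases with multiple outposts}, arXiv:2602.22184.

\bibitem{RS} Rosenzweig, M., Serfaty, S., \textit{Sharp commutator estimates of all order for Coulomb and Riesz modulated energies}, arXiv:2407.15650.

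\bibitem{ST} Saff, E. B., Totik, V., \textit{Logarithmic potentials with external fields}, Springer 1997.

\bibitem{Se} Serfaty, S., \textit{Lectures on Coulomb and Riesz gases}, arXiv:2407.21194.

\bibitem{Sh} Shcherbina, M., \textit{Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime}, J. Stat. Phys. \textbf{151} (2013), 1004--1034.

\bibitem{St} Stein, E. M., \textit{Singular integrals and differentiability properties of functions}, Princeton University Press 1970.

\end{thebibliography}
\end{document}
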